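\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gsp}{\mathfrak{sp}}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Uniformity and polynomial time in Serre's open image theorem for abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a principally polarized abelian surface over a number field of degree at most $d$. We prove that for every prime $\ell>300d$, whatever the reduction of $A$ at $\ell$, the Galois image on $A[\ell]$ either contains $\Sp(4,\F_\ell)$ or becomes reducible over $\bar\F_\ell$ on a subgroup of index at most $2$. We also prove an $\ell$-adic counterpart which is uniform in $\ell$ and in $A$. There are two applications to surfaces with $\End(A)=\Z$. For jacobians, the adelic image can be determined in deterministic polynomial time, unconditionally. The weak Bombieri--Lang conjecture implies that the index of the adelic image is bounded in terms of $d$ alone.

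\medskip
Mathematics Subject Classification: 11F80, 11G10, 11Y16
\end{abstract}

\section{Introduction}

Fix an integer $d\geq1$. Let $K$ be a number field of degree at most $d$, and $A$ a principally polarized abelian surface over $K$. We write $\End(A)$ for its ring of endomorphisms over $\bar K$. Let $G\subseteq\GSp(4,\hat\Z)$ be the image of $\Gal(\bar K/K)$ acting on the adelic Tate module $\hat T$, and let $G_m$ and $G_{\ell^\infty}$ be its images in $\GSp(4,\Z/m)$ and $\GSp(4,\Z_\ell)$. A prime $\ell$ is called {\it exceptional} if $G_\ell$ does not contain $\Sp(4,\F_\ell)$.

\begin{teo}[Serre, {[Se 86]}]\label{serre}
If $\End(A)=\Z$, then $G$ is open in $\GSp(4,\hat\Z)$.
\end{teo}

Serre asked how to make this explicit for a given curve of genus $2$. Over $\Q$, Dieulefait [Di 02] went through Mitchell's list of maximal subgroups and obtained an algorithm producing a finite set which contains the exceptional primes. It relies on Serre's modularity conjecture, since proved by Khare and Wintenberger, and it was completed and implemented in [B+ 24]. Over a general number field, Lombardo [Lo 16] bounded the exceptional primes by a polynomial in $d$ and the Faltings height, provided that $\ell$ is unramified in $K$ and $A$ is semistable at a place above $\ell$. The bounds of Zywina [Zy 19] hold in any dimension, but involve the norm of an auxiliary prime.

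In [Di 02], [Lo 16] and [B+ 24] the stabilizer of a twisted cubic is ruled out by means of the tame inertia at $\ell$. This can fail at primes of additive reduction and at primes ramified in $K$, because the exponents in Raynaud's theorem then range from $0$ to some $e>1$ and may form an arithmetic progression. Such primes can be exponentially large in the size of an equation of the curve. Our first result has no local hypothesis.

\begin{teo}\label{A}
Let $\ell>300d$ be an exceptional prime. Then $G_\ell$ has a subgroup of index at most $2$ which is reducible over $\bar\F_\ell$.
\end{teo}

Proposition \ref{ladic} is the $\ell$-adic counterpart. Together they show that, for fixed $d$, the size of $G$ is controlled by isogenies alone (theorem \ref{level}). We draw two consequences. Write $S(m)$ for the kernel of $\Sp(4,\hat\Z)\to\Sp(4,\Z/m)$.

\begin{teo}\label{B}
For each $d$ there is a deterministic algorithm, running in time polynomial in the length of its input, with the following behaviour. The input is a field $K$ of degree at most $d$ and a curve $y^2=f(x)$ of genus $2$ over $K$, with jacobian $A$. The algorithm decides whether $\End(A)=\Z$. If so, it returns the exceptional primes, an integer $M$ with $S(M)\subseteq G$, the field $K(A[M])$, the group $G_M$, and the index of $G$ in $\GSp(4,\hat\Z)$.
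\end{teo}

These data determine $G$. Indeed $g\in G$ exactly when $g\bmod M$ and the multiplier of $g$ define $K$-automorphisms of $K(A[M])$ and of $K(\mu_\infty)$ which agree on the intersection of the two fields. The algorithm uses neither modularity nor the Riemann hypothesis, and it does not factor the discriminant.

One expects that the index does not grow with $A$ at all. We are not able to prove this unconditionally. We deduce it from the weak Bombieri--Lang conjecture, which asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

\begin{teo}\label{C}
Assume the weak Bombieri--Lang conjecture. Then there is a constant $C(d)$ such that $[\GSp(4,\hat\Z):G]\leq C(d)$ whenever $\End(A)=\Z$. In particular the exceptional primes are bounded in terms of $d$.
\end{teo}

The analogue for elliptic curves is due to Turcas [Tu 26], from whom we take the idea of producing many points on one fixed Siegel variety. A proof of the conjecture was announced by Alp\"oge in December 2026 (see [Tu 26], section 1.4); we treat it as a hypothesis.

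Our substitute for tame inertia is to carry Galois-invariant tensors modulo $\ell^k$ into a Breuil--Kisin module, where they have to respect the Hodge filtration. Transporting tensors in this way is an idea of Kisin [Ki 10]. The integrality statement we need is a form of the weak full faithfulness theorem of T.~Liu [Li 07], of which we include a short proof. The use of the Hodge cocharacter to exclude subgroups goes back to Serre, and the use of isogeny estimates to Masser and W\"ustholz [M-W 93].

Throughout, $c$ denotes a positive integer depending only on $d$, not always the same.

\section{Main Tools}

\subsection{Subgroups of $\GSp(4,\F_\ell)$}

We use Mitchell's classification in the following form ([Mi 14]; see also [B-H-R 13], tables 8.12 and 8.13, and [Lo 16]). Let $\ell>7$, and let $\Gamma\subseteq\GSp(4,\F_\ell)$ be a subgroup not containing $\Sp(4,\F_\ell)$. Then one of the following holds:

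\medskip
\noindent 1) a subgroup of index at most $2$ of $\Gamma$ is reducible over $\bar\F_\ell$;\\
2) $\Gamma$ stabilizes a twisted cubic defined over $\F_\ell$;\\
3) a subgroup of index at most $2$ of the projective image of $\Gamma$ embeds in $S_6$, in $A_7$, or in an extension of $A_5$ or $S_5$ by $(\Z/2)^4$.

\medskip
In case 3) the projective image has order prime to $\ell$, and its elements have order at most $24$.

\subsection{The tensor of a twisted cubic}

Give the four standard basis vectors the weights $0,0,1,1$, and give the standard basis vectors of an $r$-th tensor power the sums $w_i$ of these weights. We call an endomorphism of the tensor power {\it triangular} if its $(i,j)$ entry is zero whenever $w_i>w_j$.

Let $k$ be an algebraically closed field of characteristic $0$ or greater than $7$, and identify $k^4$ with $\Sym^3(k^2)$. Let $\Omega_0\in\End(k^4\otimes k^4)$ be the ${\rm SL}(2)$-equivariant projector onto the summand $\Sym^6(k^2)$. Let $\mathcal{Y}$ be its orbit under conjugation by $\GL(4)$. Both are defined over the prime field.

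\begin{lema}\label{orbit}
The orbit $\mathcal{Y}$ is Zariski closed and has no triangular point.
\end{lema}

\pf The image of $\Omega_0$ is spanned by the vectors $v\otimes v$ with $v$ on the cone over the twisted cubic. It therefore determines the quadrics containing the cubic, and so the cubic itself. Hence the stabilizer of $\Omega_0$ is $H=\Sym^3\GL(2,k)$. By a theorem of Kempf [Ke 78], the stabilizer of a point whose orbit is not closed lies in the parabolic subgroup of a cocharacter which drives the point out of its orbit. This parabolic subgroup is proper here, since the centre of $\GL(4)$ acts trivially. As $H$ is irreducible, $\mathcal{Y}$ is closed.

Put $\mu(t)={\rm diag}(1,1,t,t)$. If $\Omega\in\mathcal{Y}$ is triangular, then $\mu(t)\cdot\Omega$ has a limit as $t\to\infty$. The limit lies in $\mathcal{Y}$ and is fixed by $\mu$. So every $\mu(t)$ is conjugate to an element of $H$, and has eigenvalues $\alpha,\alpha\beta,\alpha\beta^2,\alpha\beta^3$. Two of them coincide, which gives $\beta^6=1$ and then $t^6=1$. This cannot hold for all $t$. \fin

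\subsection{The action of the decomposition group}

Let $F$ be a finite extension of $\Q_\ell$, of ramification index $e$, over which $A$ is defined and semistable. Let $W$ be the ring of Witt vectors of its residue field, $\pi$ a uniformizer, and $E(u)\in W[u]$ the Eisenstein polynomial of $\pi$. Put $\gS=W[[u]]$, with Frobenius $\varphi(u)=u^\ell$. Let $\mathcal{O}$ be the completed maximal unramified extension of the $\ell$-adic completion of $\gS[1/u]$. It is a discrete valuation ring with uniformizer $\ell$.

The lattice $T=T_\ell(A)(-1)$ is semistable, with two Hodge--Tate weights equal to $0$ and two equal to $1$ (with a suitable sign convention). Kisin ([Ki 06], (1.3.15) and (2.1.15)) attaches to it a free $\gS$-module $\gM$ of rank $4$ with a semilinear map $\varphi$, having the following properties.

\medskip
\noindent a) The cokernel of $\varphi^*\gM\to\gM$ is free of rank $2$ over $\gS/E=\mathcal{O}_F$.\\
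b) There is an isomorphism $T\otimes\mathcal{O}\cong\gM\otimes\mathcal{O}$, under which $(\gM/\ell^k)[1/u]$ is Fontaine's \'etale $\varphi$-module of $T/\ell^k$ restricted to $F(\pi^{1/\ell^\infty})$.

\medskip
By a), there is a basis of $\gM$ in which $\varphi$ has matrix $\Delta Y$, where $\Delta={\rm diag}(1,1,E,E)$ and $Y\in\GL(4,\gS)$. Let $B\in\GL(4,\mathcal{O})$ be the matrix of the isomorphism in b).

\begin{prop}\label{transfer}
Let $r\geq1$. There is an integer $\gamma\geq0$, depending only on $F,\pi,r$ and equal to $0$ if $re<\ell-1$, with the following property. Let $k\geq1$, let $\Omega$ be a $\Gal(\bar F/F)$-equivariant endomorphism of $T^{\otimes r}/\ell^k$, and put $f=B^{\otimes r}\Omega(B^{\otimes r})^{-1}$. Then $\ell^\gamma f$ has its entries in $\gS/\ell^k$ and is triangular modulo $E$.
\end{prop}

\pf Put $\Psi=(\Delta Y)^{\otimes r}$ and $\Psi'=E^r\Psi^{-1}$. Both have entries in $\gS$. By b), the matrix $f$ has entries in $(\gS/\ell^k)[1/u]$ and satisfies $f\Psi=\Psi\varphi(f)$. Hence
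$$E^r\varphi(f)=\Psi'f\Psi,\qquad E^rf=\Psi\varphi(f)\Psi'.$$
Let $J$ be the ideal of those $s\in\gS$ for which $sf$ has entries in $\gS/\ell^k$. It contains $\ell^k$ and a power of $u$. Since $\gS$ is free over $\varphi(\gS)$ with basis $1,u,\dots,u^{\ell-1}$, the corresponding ideal for $\varphi(f)$ is $\varphi(J)\gS$. Therefore
$$E^rJ\subseteq\varphi(J)\gS,\qquad E^r\varphi(J)\subseteq J.\eqno(2.1)$$
Modulo $\ell$ the ideal $J$ becomes some $(u^m)$, and the first inclusion gives
$$m\leq re/(\ell-1).\eqno(2.2)$$
If $re<\ell-1$, it follows that $J=\gS$.

In general we claim that one power of $\ell$ lies in all ideals of finite colength satisfying (2.1). Suppose that $J_i$ are such ideals with $\ell^i\notin J_i$. Let $\gm$ be the maximal ideal of $\gS$. The rings $\gS/\gm^j$ are finite. So, after passing to a subsequence, there is an ideal $I$ such that for every $j$ we have $J_i+\gm^j=I+\gm^j$ for large $i$. By Krull's intersection theorem $I$ satisfies (2.1), and by (2.2) it is not contained in $\ell\gS$. Write $I[1/\ell]=(P)$, with $P$ a distinguished polynomial. Then $\varphi(P)$ divides $E^rP$ and $P$ divides $E^r\varphi(P)$ in $\gS[1/\ell]$.

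The first divisibility shows that $P(0)\neq0$. Suppose that $P$ is not constant, and let $\rho_-\leq\rho_+<1$ be the least and the greatest absolute value of its roots. For $\varphi(P)$ these numbers are $\rho_-^{1/\ell}$ and $\rho_+^{1/\ell}$. The first divisibility forces $\rho_+^{1/\ell}=|\pi|$, and the second forces $\rho_-=|\pi|$. These are incompatible, so $P=1$. Thus $I$ contains a power of $\ell$, and therefore some $\gm^j$. For large $i$ we get $\gm^j\subseteq J_i+\gm^{j+1}$, and then $\gm^j\subseteq J_i$ by Nakayama's lemma. This contradiction proves the claim and defines $\gamma$.

Finally, put $f'=\ell^\gamma f$. We have $f'\Delta^{\otimes r}=\Delta^{\otimes r}f''$, where $f''=Y^{\otimes r}\varphi(f')(Y^{\otimes r})^{-1}$ has entries in $\gS/\ell^k$. That is, $f'_{ij}E^{w_j}=E^{w_i}f''_{ij}$. As $E$ is not a zero divisor in $\gS/\ell^k$, it divides $f'_{ij}$ when $w_i>w_j$. \fin

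\noindent Remark: The statement and its proof are the same for abelian varieties of any dimension.

\medskip
We recall two facts on semistable reduction at a place $v\mid\ell$ of $K$ ([Gr 72]). First, $A$ is semistable over $K_v(A[12])$. Secondly, if $\ell\geq7$, it becomes semistable over an extension of $K_v$ of ramification index at most $12$. Indeed the finite monodromy group is then tame, and a generator has an integral characteristic polynomial of degree $4$.

\subsection{Isogenies}

Assume that $\End(A)=\Z$, and let $K'/K$ be a finite extension. Let $R\subseteq\End(\hat T)$ be the closed subring generated by $\Gal(\bar K/K')$. It is open by theorem \ref{serre}. We define $b(K')$ to be the least positive integer such that
$$b(K')\,\End(\hat T)\subseteq R.$$
If $\Gal(\bar K/K')$ acts reducibly on $A[\ell]\otimes\bar\F_\ell$, then $\ell$ divides $b(K')$.

With Galois acting by left multiplication, $\End(\hat T)$ is the Tate module of $A^4$. Hence $R$ is the Tate module of an abelian variety $A_R$ over $K'$ which is isogenous to $A^4$. Let $h$ be the maximum of $2$ and the stable Faltings height of $A$.

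\begin{lema}\label{isog}
We have $b(K')\leq(h\,[K':\Q])^{\kappa}$ for an effective absolute constant $\kappa$.
\end{lema}

\pf By the isogeny theorem of Masser and W\"ustholz, in the explicit form of [G-R 14], theorem 1.4, there is an isogeny $A^4\to A_R$ of degree $\delta\leq(h[K':\Q])^\kappa$. Since $\End(A)=\Z$, it acts on Tate modules as right multiplication by a rational matrix. Its image is therefore a left ideal of $\End(\hat T)$, of index $\delta$ in $R$. This ideal contains $\delta\cdot1$, and so it contains $\delta\,\End(\hat T)$. \fin

\section{Study of the Images}

\subsection{The images modulo $\ell$}

We prove theorem \ref{A}. Let $\ell>300d$. We have to exclude cases 2) and 3) of section 2.1. Choose a field $F$ as in section 2.3, containing a completion of $K$, with $e\leq12d$.

Suppose that $G_\ell$ stabilizes a twisted cubic. Then it commutes with a point $\Omega\in\mathcal{Y}(\F_\ell)$. Apply proposition \ref{transfer} with $r=2$ and $k=1$, so that $\gamma=0$. The matrix $f$ has entries in $\gS/\ell$. It satisfies the equations of $\mathcal{Y}$, because it is conjugate to $\Omega$. Its reduction modulo $u$ is then a triangular point of $\mathcal{Y}$, against lemma \ref{orbit}.

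Suppose that $G_\ell$ falls in case 3). The projective image of the inertia group of $F$ has order prime to $\ell$. It is therefore cyclic, of order at most $24$. Enlarging $F$, we may assume that $\Gal(\bar F/F)$ acts on $T/\ell$ by scalars and that $e\leq288d<\ell-1$. Now every element of $M_4(\F_\ell)$ is equivariant. Proposition \ref{transfer} with $r=k=1$, followed by reduction modulo $u$, gives a unital ring homomorphism from $M_4(\F_\ell)$ to the triangular matrices over the residue field of $F$. A diagonal block is then a representation of $M_4(\F_\ell)$ of dimension $2$, which is impossible. \fin

\subsection{The $\ell$-adic images}

\begin{prop}\label{ladic}
There is a constant $c=c(d)$ with the following property. Let $\ell$ be any prime and $a\geq1$. Let $\Gamma$ be a closed normal subgroup of $G_{\ell^\infty}$, trivial modulo $\ell^2$, whose $\Z_\ell$-span contains $\ell^aM_4(\Z_\ell)$. Then the closed commutator subgroup of $\Gamma$ contains every element of $\Sp(4,\Z_\ell)$ congruent to $1$ modulo $\ell^{ca}$.
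\end{prop}

\pf Let $\mathcal{L}$ be the $\Z_\ell$-span of $\log\Gamma$. It is stable under conjugation by $G_{\ell^\infty}$. If $g=\exp X\in\Gamma$, then $g\in\Z_\ell[X/\ell^2]$, so by Cayley--Hamilton $\ell^6g$ is a $\Z_\ell$-combination of $1,X,X^2,X^3$. Hence
$$\ell^{a+6}M_4(\Z_\ell)\subseteq\Z_\ell+\mathcal{L}+\mathcal{L}^2+\mathcal{L}^3.\eqno(3.1)$$
Let $\mathcal{B}\subseteq\gsp_4(\Z_\ell)$ be the span of the brackets $[X_1,[X_2,\dots,X_j]\dots]$ with $2\leq j\leq12$ and $X_1,\dots,X_j\in\log\Gamma$. We first show that, for some $c=c(d)$,
$$\mathcal{B}\supseteq\ell^{ca}\gsp_4(\Z_\ell).\eqno(3.2)$$

\noindent$\bullet$ {\it Passage to a limit.} If (3.2) is false, there are data $(K_i,A_i,\ell_i,a_i,\Gamma_i)$ for which it fails with $c=i$. Fix a non-principal ultrafilter on the indices, and take all limits along it. Given rings $D_i$ with valuations $v$ such that $v(\ell_i)=1$, put
$$D^*=\{(x_i):\lim v(x_i)/a_i>-\infty\}\,/\,\{(x_i):\lim v(x_i)/a_i=+\infty\}.$$
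If the $D_i$ are fields, $D^*$ is a field of characteristic $0$. Let $\mathbf{Q}$ be the field obtained from the $\Q_{\ell_i}$.

Choose $11$ generators of each $\mathcal{L}_i$. Their classes span a subspace $\mathfrak{l}$ of $M_4(\mathbf{Q})$, which generates $M_4(\mathbf{Q})$ as an algebra by (3.1). The Lie algebra generated by $\mathfrak{l}$ is thus absolutely irreducible. So its derived algebra $\gh\subseteq\gsp_4(\mathbf{Q})$ is semisimple and absolutely irreducible. Since $\dim\gh\leq10$, it is spanned by the brackets of length between $2$ and $12$ in the generators.

If $\gh$ were $\gsp_4(\mathbf{Q})$, some $10\times10$ minor formed from these brackets would have $\lim v/a_i<\infty$, contrary to the choice of the data. The only other irreducible semisimple subalgebra of $\gsp_4$ over $\bar{\mathbf{Q}}$ is $\mathfrak{sl}_2$ acting by $\Sym^3$, because the tensor product representation of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ is orthogonal. The $\gh$-equivariant projector of the tensor square onto its $7$-dimensional constituent is unique. It is therefore a point $\Omega\in\mathcal{Y}(\mathbf{Q})$. Every sequence $g_i\in G_{\ell_i^\infty}$ defines a matrix which normalizes $\mathfrak{l}$ and $\gh$, and hence fixes $\Omega$.

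Represent $\Omega$ by $\ell_i^{-s_i}\Omega_i$, with $\Omega_i$ integral and $s_i\geq0$, $\lim s_i/a_i<\infty$. Choose $g_i$ so that the commutator of $g_i\otimes g_i$ with $\Omega_i$ has the least possible valuation. We find that $\Omega_i$ commutes with the whole of $G_{\ell_i^\infty}$ modulo $\ell_i^{k_i}$, for integers $k_i$ with $\lim k_i/a_i=\infty$.

\medskip
\noindent$\bullet$ {\it The contradiction.} Let $F_i$ be a completion of $K_i(A_i[12])$ above $\ell_i$. Its degree over $\Q_{\ell_i}$ is bounded in terms of $d$. Fix once and for all a uniformizer of every local field. The constant $\gamma_i$ of proposition \ref{transfer}, for $r=2$, is zero when $\ell_i$ is large, and the remaining primes account for only finitely many fields. So the $\gamma_i$ are bounded. The proposition gives matrices $f_i$ over $\gS_i$, triangular modulo $(E_i,\ell_i^{k_i})$, with
$$f_i\equiv\ell_i^{\gamma_i}B_i^{\otimes2}\,\Omega_i\,(B_i^{\otimes2})^{-1}\pmod{\ell_i^{k_i}}.$$
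Apply the construction $D^*$ to the rings $\gS_i[1/\ell_i]$ and $\mathcal{O}_i[1/\ell_i]$, with their $\ell_i$-adic valuations, and to the fields $F_i$. We obtain a subring $\mathbf{S}$ of a field $\mathbf{E}$, and a homomorphism from $\mathbf{S}$ to a field $\mathbf{F}$ given by reduction modulo the $E_i$. The class of $(\ell_i^{-\gamma_i-s_i}f_i)$ has entries in $\mathbf{S}$. It is conjugate to $\Omega$ under $\GL(4,\mathbf{E})$, so it satisfies the equations of $\mathcal{Y}$ over $\Q$. Its image over $\mathbf{F}$ is a triangular point of $\mathcal{Y}$. This contradicts lemma \ref{orbit} and proves (3.2).

\medskip
\noindent$\bullet$ {\it Return to the group.} Put $m=ca+1$. Let $w$ be one of the brackets spanning $\mathcal{B}$, of length $j$. The corresponding iterated commutator of the elements $\exp(\ell^mX_1),\dots,\exp(\ell^mX_j)$ of $\Gamma$ is congruent to $1+\ell^{jm}w$ modulo $\ell^{(j+1)m}$. Its powers provide, for every $s\geq12m$, an element congruent to $1+\ell^sw$ modulo $\ell^{s+m}$. By (3.2), products of such elements give $1+\ell^{s+m-1}Z$ modulo $\ell^{s+m}$ for every $Z\in\gsp_4(\Z_\ell)$. So the commutator subgroup fills every layer of the congruence filtration of $\Sp(4,\Z_\ell)$ from level $\ell^{13m}$ on. The proposition follows by successive approximation. \fin

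\subsection{Conclusion}

Assume that $\End(A)=\Z$. Let $\Sigma$ be the finite set consisting of the primes $\ell\leq300d$ and the exceptional primes, and put $n=\prod_{\ell\in\Sigma}\ell^2$.

\begin{teo}\label{level}
There is a constant $c=c(d)$ such that $G\supseteq S(M)$ for some multiple $M$ of $n$ which is composed of primes in $\Sigma$ and divides $\bigl(n\cdot b(K(A[n]))\bigr)^c$.
\end{teo}

\pf Let $\ell\notin\Sigma$, and let $N$ be the kernel of $G\to\prod_{p\neq\ell}\GSp(4,\Z_p)$. The Sylow $\ell$-subgroups of $\GL(4,\Z_p)$ are abelian, because $\ell>4$. Those of $G_\ell$ are not. So the image of $N$ in $G_\ell$ is a normal subgroup containing an element of order $\ell$, and hence it contains $\Sp(4,\F_\ell)$. The closed commutator subgroup of $N$ is then a subgroup of $\Sp(4,\Z_\ell)$ which maps onto $\Sp(4,\F_\ell)$. By Serre's lifting lemma ([Se 86]) it is all of $\Sp(4,\Z_\ell)$. Therefore
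$$G\supseteq\prod_{\ell\notin\Sigma}\Sp(4,\Z_\ell).\eqno(3.3)$$

For $\ell\in\Sigma$, let $\Gamma_\ell$ be the $\ell$-adic image of $\Gal(\bar K/K(A[n]))$. It is a pro-$\ell$ group, so the joint image at the primes of $\Sigma$ is $\prod\Gamma_\ell$. Proposition \ref{ladic} applies to $\Gamma_\ell$ with $a_\ell=2+v_\ell(b(K(A[n])))$. Put $M=\prod_{\ell\in\Sigma}\ell^{ca_\ell}$. The projection of $G\cap\Sp(4,\hat\Z)$ to the primes of $\Sigma$ contains that of $S(M)$, and (3.3) finishes the proof. \fin

\section{The algorithm}

We prove theorem \ref{B}. Let $L\geq2$ be the length of the input. The Faltings height of a jacobian of genus $2$ is bounded linearly, and effectively, by the height of an equation of the curve (use Thomae's formulae and [Pa 12]). Thus $h\leq cL$.

\begin{lema}\label{size}
If $\End(A)=\Z$, then $n\leq L^{c_1}$ with $c_1=c_1(d)$ effective, and the integer $M$ of theorem \ref{level} is at most $L^c$.
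\end{lema}

\pf Let $n_1$ be the product of the exceptional primes greater than $300d$, and let $t$ be their number. By theorem \ref{A} there is an extension $K'/K$ of degree at most $2^t$ such that all of them divide $b(K')$. Lemma \ref{isog} gives $n_1\leq(2^tdh)^\kappa$. Since $n_1\geq t!$, we have $2^{t\kappa}\leq c\sqrt{n_1}$, and this bounds $n_1$ and $n$. As $[K(A[n]):K]\leq n^{16}$, a second use of lemma \ref{isog} bounds $M$. \fin

Put $G^0=G\cap\Sp(4,\hat\Z)$, and let $G^0_m$ be its reduction modulo $m$.

\begin{lema}\label{compute}
The field $K(A[m])$ and the subgroups $G^0_m\subseteq G_m$ of ${\rm Aut}(A[m])$ can be computed in time $(mL)^c$.
\end{lema}

\pf The jacobian has a model in $\mathbb{P}^{15}$ whose equations and addition law are given by universal polynomials in the coefficients of $f$ ([C-F 96]). The addition law consists of finitely many tuples of forms. At each pair of points, every tuple either vanishes or represents the sum, and some tuple does not vanish. Multiplication by $m$ takes $O(\log m)$ additions. It is therefore represented in the same sense by $m^{O(1)}$ tuples of degree $m^{O(1)}$, with coefficients of length $(mL)^{O(1)}$; compare [Pi 90]. The set $A[m]$ is cut out by requiring all these tuples to be proportional to the origin.

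This is a zero-dimensional system in a fixed number of variables, and it can be solved in polynomial time ([Ch 84]). The Galois closure of $K(A[m])$ over $\Q$ has degree at most $d!\,m^{16d}$. So this field and its Galois group $\Pi$ are found in polynomial time by repeated factorization of polynomials ([La 85]). Let $\Pi_K$ be the subgroup fixing $K$. Then $G_m$ is the image of $\Pi_K$. By the Kronecker--Weber theorem, $G^0_m$ is the image of $\Pi_K\cap[\Pi,\Pi]$. \fin

The algorithm has three steps.

\medskip
\noindent$\bullet$ Take a prime $\ell$ with $L^{c_1}<\ell\leq2L^{c_1}$; we may assume that $\ell>13$. Compute $G_\ell$. If $\ell$ is exceptional, then $\End(A)\neq\Z$ by lemma \ref{size}. If it is not, then $\End(A)=\Z$. Indeed all endomorphisms are defined over $K(A[3])$ ([Si 92]). The degree of this field over $K$ is prime to $\ell$, so the Galois image over it still contains $\Sp(4,\F_\ell)$.

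\medskip
\noindent$\bullet$ Compute $G_\ell$ for all $\ell\leq L^{c_1}$. The orders of $G_\ell$ and of its image under the cyclotomic character show which primes are exceptional. This gives $\Sigma$ and $n$.

\medskip
\noindent$\bullet$ Run in increasing order through the multiples $M$ of $n$ composed of primes in $\Sigma$, and stop when
$$|G^0_{nM}|=|G^0_M|\cdot[S(M):S(nM)].$$
By theorem \ref{level} and lemma \ref{size}, this happens for some $M\leq L^c$. The equality says that $G\cap S(M)$ maps onto $S(M)/S(nM)$. For $\ell\in\Sigma$ we have $\ell^2\mid M$, so the $\ell$-th power map carries each layer of the congruence filtration of the $\ell$-part of $S(M)$ onto the next one. With (3.3), this gives $S(M)\subseteq G$. Finally,
$$[\GSp(4,\hat\Z):G]=[K\cap\Q^{ab}:\Q]\cdot[\Sp(4,\Z/M):G^0_M],$$
and the first factor is the index of $\Pi_K[\Pi,\Pi]$ in $\Pi$. \fin

\noindent Remark: We obtained the constant of proposition \ref{ladic} by a compactness argument. It enters the estimate of the running time, but the algorithm does not need to know it. We make no claim of practical efficiency.

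\section{Uniformity}

We prove theorem \ref{C}, so we assume the weak Bombieri--Lang conjecture. Let $\mathcal{X}$ be the moduli space of principally polarized abelian varieties of dimension $66$ with a full level $797$ structure. The prime $797$ exceeds $12\cdot66$, so every positive-dimensional subvariety of $\mathcal{X}$ is of general type, by a theorem of Brunebarbe [Br 20]. For such a variety, the conjecture and the results of Abramovich and Voloch ([A-V 96], theorem 1.7, completed by [Ab 97]) give a non-decreasing function $U$ such that
$$|\mathcal{X}(K'')|\leq U([K'':\Q])\eqno(5.1)$$
for every number field $K''\supseteq\Q(\mu_{797})$. The same deduction is made for surfaces in [Tu 26], lemma 2.2. This is our only use of the conjecture.

\begin{prop}\label{unif}
If $\End(A)=\Z$, then $b(K')$ is bounded in terms of $[K':\Q]$.
\end{prop}

\pf Let $A_R$ be as in section 2.4. By Zarhin's trick, $(A_R\times A_R^\vee)^4$ has a principal polarization over $K'$. Give
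$$X=A\times(A_R\times A_R^\vee)^4$$
the product polarization $\lambda_X$. This variety has dimension $66$ and is isogenous to $A^{33}$. The group $\Lambda=\Hom(A,X)$ is a positive definite integral lattice of rank $33$ for the form
$$(x,y)=\lambda_A^{-1}x^\vee\lambda_Xy\in\End(A)=\Z.$$
It represents $1$, so it is primitive. The isogeny $A\otimes\Lambda\to X$ identifies the rational adelic Tate module of $X$ with $\hat T\otimes\Lambda\otimes\Q$, and the Weil pairing with the product of the two forms. In particular it has degree $\delta=(\det\Lambda)^2$.

By weak approximation, every class in the genus of $\Lambda$ contains a lattice $g\Lambda$, where $g$ is an isometry of $\Lambda\otimes\mathbb{A}_f$ whose component at $797$ is trivial. The lattice $(1\otimes g)\hat T(X)$ is self-dual and stable under $\Gal(\bar K/K')$. It is thus the Tate module of a principally polarized abelian variety $X_g$ over $K'$. We have $X_g[797]\cong X[797]$, and the lattice $\Hom_{\bar K}(A,X_g)$ is isometric to $g\Lambda$. So distinct classes in the genus give distinct points of $\mathcal{X}$ over the single field $K'(X[797])$. By (5.1), the class number of $\Lambda$ is bounded in terms of $[K':\Q]$.

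Up to isometry there are only finitely many primitive positive definite lattices of a given rank at least $3$ and of bounded class number ([Ma 37]). Hence $\delta$ is bounded. From
$$\delta\,\hat T(X)\subseteq\hat T\otimes\Lambda\subseteq\hat T(X)$$
we see that $\delta\,\End(\hat T)$ preserves $\hat T(X)$, and so also its direct summand $R$. Since $1\in R$, we obtain $\delta\,\End(\hat T)\subseteq R$, that is, $b(K')\leq\delta$. \fin

By theorem \ref{A}, an exceptional prime $\ell>300d$ divides $b(K')$ for some extension $K'/K$ of degree at most $2$. Proposition \ref{unif} therefore bounds the primes in $\Sigma$, and hence $n$, in terms of $d$. The degree of $K(A[n])$ is then bounded, and the proposition bounds $b(K(A[n]))$. Theorem \ref{level} now gives a bounded $M$ with $S(M)\subseteq G$. The multiplier maps $G$ onto a subgroup of index at most $d$ of $\hat\Z^*$, so
$$[\GSp(4,\hat\Z):G]\leq d\cdot|\Sp(4,\Z/M)|.$$
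This proves theorem \ref{C}. \fin

\noindent Remark: The last paragraph shows, with no hypothesis, that a bound for $b(K')$ in terms of $[K':\Q]$ implies a uniform open image theorem for these surfaces. That bound is the one ingredient of theorem \ref{C} which we have not proved unconditionally.

\section{Bibliography}

\begin{description}
\item[{[Ab 97]}] Abramovich, D., {\it A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. {\bf 128} (1997) 481--494
\item[{[A-V 96]}] Abramovich, D., Voloch, J.F., {\it Lang's conjectures, fibered powers, and uniformity}, New York J. Math. {\bf 2} (1996) 20--34
\item[{[B+ 24]}] Banwait, B., Brumer, A., Kim, H.J., Klagsbrun, Z., Mayle, J., Srinivasan, P., Vogt, I., {\it Computing nonsurjective primes associated to Galois representations of genus $2$ curves}, Contemp. Math. {\bf 796} (2024)
\item[{[B-H-R 13]}] Bray, J., Holt, D., Roney-Dougal, C., {\it The maximal subgroups of the low-dimensional finite classical groups}, (2013) Cambridge University Press
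\item[{[Br 20]}] Brunebarbe, Y., {\it A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup. {\bf 53} (2020)
\item[{[C-F 96]}] Cassels, J.W.S., Flynn, E.V., {\it Prolegomena to a middlebrow arithmetic of curves of genus $2$}, (1996) Cambridge University Press
\item[{[Ch 84]}] Chistov, A., {\it An algorithm of polynomial complexity for factoring polynomials, and determination of the components of a variety in subexponential time}, Zap. Nauchn. Sem. LOMI {\bf 137} (1984) 124--188
\item[{[Di 02]}] Dieulefait, L., {\it Explicit determination of the images of the Galois representations attached to abelian surfaces with $\End(A)=\Z$}, Experiment. Math. {\bf 11} (2002) 503--512
\item[{[G-R 14]}] Gaudron, \'E., R\'emond, G., {\it Polarisations et isog\'enies}, Duke Math. J. {\bf 163} (2014) 2057--2108
\item[{[Gr 72]}] Grothendieck, A., {\it Mod\`eles de N\'eron et monodromie}, SGA 7 I, expos\'e IX, Lect. Notes in Math. {\bf 288} (1972)
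\item[{[Ke 78]}] Kempf, G., {\it Instability in invariant theory}, Ann. of Math. {\bf 108} (1978) 299--316
\item[{[Ki 06]}] Kisin, M., {\it Crystalline representations and $F$-crystals}, Progr. Math. {\bf 253} (2006) 459--496
\item[{[Ki 10]}] Kisin, M., {\it Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. {\bf 23} (2010) 967--1012
\item[{[La 85]}] Landau, S., {\it Factoring polynomials over algebraic number fields}, SIAM J. Comput. {\bf 14} (1985) 184--195
\item[{[Li 07]}] Liu, T., {\it Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup. {\bf 40} (2007) 633--674
\item[{[Lo 16]}] Lombardo, D., {\it Explicit surjectivity of Galois representations for abelian surfaces and $\GL_2$-varieties}, J. Algebra {\bf 460} (2016) 26--59
\item[{[Ma 37]}] Magnus, W., {\it \"Uber die Anzahl der in einem Geschlecht enthaltenen Klassen von positiv-definiten quadratischen Formen}, Math. Ann. {\bf 114} (1937) 465--475
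\item[{[M-W 93]}] Masser, D., W\"ustholz, G., {\it Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. {\bf 25} (1993) 247--254
\item[{[Mi 14]}] Mitchell, H., {\it The subgroups of the quaternary abelian linear group}, Trans. Amer. Math. Soc. {\bf 15} (1914) 379--396
\item[{[Pa 12]}] Pazuki, F., {\it Theta height and Faltings height}, Bull. Soc. Math. France {\bf 140} (2012) 19--49
\item[{[Pi 90]}] Pila, J., {\it Frobenius maps of abelian varieties and finding roots of unity in finite fields}, Math. Comp. {\bf 55} (1990) 745--763
\item[{[Se 86]}] Serre, J-P., {\it Oeuvres}, vol. 4, 1--55, (2000) Springer-Verlag
\item[{[Si 92]}] Silverberg, A., {\it Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra {\bf 77} (1992) 253--262
\item[{[Tu 26]}] Turcas, G., {\it On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015
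\item[{[Zy 19]}] Zywina, D., {\it An effective open image theorem for abelian varieties}, preprint (2019)
\end{description}

\end{document}
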